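\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{case}{Case}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title{The filling problem with random plaquettes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Keep each $(k+1)$-cell of $\Z^n$ with probability $p$, and try to fill the boundary of a large box with the cells that were kept. We prove that in high dimension the probability of success passes from an area law to a perimeter law at $p=(a_k+o(1))/2n$, where $a_k$ is explicit and independent of the coefficients. We also locate the deconfinement transition of Ising lattice gauge theory, confirming the mean-field prediction, and we find the corresponding phase transition for cycles in the cube.
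\end{abstract}

\maketitle

\section{Introduction}

A filling inequality says how many cells are needed to fill a cycle. Dotterrer \cite{D} proved that a $k$-cycle $z$ in the $n$-dimensional cube $Q_n$ can be filled mod $2$ with $O_k(\norm{z}^{(k+1)/k})$ cells, whatever the value of $n$. One of his motivations was the role that such inequalities play in the topology of random complexes, from Burtin's theorem on the cube \cite{B} to the work of Linial and Meshulam \cite{LM}; see also \cite{DK}, \cite{KPR}. There the question is whether a cycle can be filled at all when only a random set of cells is available.

For $0$-cycles this is percolation, and the answer in high dimension is classical. Ajtai, Koml\'os and Szemer\'edi \cite{AKS} showed that the giant component of $Q_n$ appears at $p\sim1/n$. Kesten \cite{K}, among others, showed that the critical probability of $\Z^n$ is asymptotic to $1/2n$.

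The question for higher-dimensional cycles was raised in 1983 by Aizenman, Chayes, Chayes, Fr\"ohlich and Russo \cite{ACCFR}. For small $p$, the probability of filling a large loop is exponentially small in its area. For $p$ near $1$, it is only exponentially small in its perimeter. They located the transition in $\Z^3$ by duality with bond percolation, subject to a statement later proved in \cite{GM}. Duality is also behind the recent results in codimension two \cite{DS2} and in the middle dimension of a torus \cite{DKS}. It gives little help when $k$ is fixed and $n$ is large, and in that regime we know of no earlier determination of even the order of magnitude of the transition point.

The two laws come from lattice gauge theory, where they distinguish confinement from deconfinement. The simplest example is Wegner's Ising gauge theory \cite{W}, whose Wilson loops are filling probabilities in a dependent plaquette model. Mean-field calculations going back to Balian, Drouffe and Itzykson (\cite{BDI}, see \cite{DZ}) predict its transition point in high dimension. These calculations rest on a local magnetization which, by Elitzur's theorem \cite{E}, is in fact always zero.

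\bigskip

We determine both transition points asymptotically. Fix $k\geq1$ and put $r=2k+2$. Let $t^*$ be the unique root in $(0,1)$ of
$$r(1-t)+\bigl(1+(r-1)t\bigr)\log t=0,$$
let $I(m)=\frac{1+m}2\log(1+m)+\frac{1-m}2\log(1-m)$, and set
$$a_k=\frac{-\log t^*}{(1-t^*)^{r-1}},\qquad b_k=\min_{0<m\leq1}\frac{r\,I(m)}{m^r}.$$
For loops, $a_1\approx3.907$ and $b_1\approx2.755$. Below, $B$ is a $(k+1)$-dimensional box in $\Z^n$, with area $\norm{B}$ and perimeter $\norm{\partial B}$.

\begin{mainthm}\label{A}
For every $k\geq1$ and $\eta>0$ there are $\kappa,C>0$ such that the following holds whenever $n$ and all sides of $B$ are at least $C$. Keep the $(k+1)$-cells of $\Z^n$ independently with probability $p$, and take coefficients in $\Z$ or in any field. Then
$$\P(\partial B\text{ can be filled})\ \begin{cases}\leq e^{-\kappa\norm{B}}&\text{if }2np\leq a_k-\eta,\\[2pt] \geq n^{-C\norm{\partial B}}&\text{if }2np\geq a_k+\eta.\end{cases}$$
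\end{mainthm}

\begin{mainthm}\label{B}
With the same quantifiers, the Wilson loop expectations of Ising gauge theory on the $k$-cells of $\Z^n$, at inverse temperature $\beta$ and with free boundary conditions, satisfy
$$\langle s_{\partial B}\rangle\ \begin{cases}\leq e^{-\kappa\norm{B}}&\text{if }2n\beta\leq b_k-\eta,\\[2pt] \geq n^{-C\norm{\partial B}}&\text{if }2n\beta\geq b_k+\eta.\end{cases}$$
\end{mainthm}

The same arguments show that the random $(k+1)$-dimensional subcomplex of $Q_n$ changes phase at $p\sim a_k/n$ (Theorem \ref{cube}). These results are asymptotic in $n$. We do not prove that for a fixed $n$ the area law ends exactly where the perimeter law begins.

The constant $a_k$ is a familiar one. It is the threshold of Aronshtam and Linial \cite{AL} and Linial and Peled \cite{LP} for real top homology of random simplicial complexes of dimension $2k+1$, whose incidence graphs have the same local limit as ours. However, a local limit only detects objects of positive density, and a surface spanning a loop may have density as small as we like. The main step of our proof overcomes this. If a thin surface appears with probability that is not too small, then a slightly damaged copy of it is typical. Superposing many such copies produces a chain of positive density with very little boundary, and that can be ruled out.

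We borrow several tools. Pinning is due to Montanari \cite{M} and Raghavendra and Tan \cite{RT}; it was applied to ranks in \cite{CEGHR} and to free energies in \cite{JKR}. Our count of sparse surfaces is modelled on the heavy and light faces of \cite{ALLM}, and our description of dense ones is in the spirit of Sapozhenko's containers \cite{S}. The passage from rare to typical uses an inequality of Grimmett and Piza \cite{GP}. The last step of the perimeter law is the duality argument of \cite{ACCFR}.

Section \ref{notation} fixes notation. In Section \ref{finite} we solve both models in a finite box, up to errors of vanishing density. In Section \ref{lattice} we deduce the two laws; the area law splits into two cases, according to the geometry of the filling. Two numerical lemmas are postponed to Section \ref{tech}, and the last section treats the cube.

\section{Some notation}\label{notation}

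We call cells of dimensions $k+1$, $k$ and $k-1$ \emph{plaquettes}, \emph{faces} and \emph{ridges}. A plaquette $\sigma$ has $r$ faces. If $\tau$ is one of them, $\sigma_\tau$ denotes the set of the other $r-1$. Two faces lie in at most one common plaquette, so for fixed $\tau$ the sets $\sigma_\tau$ are disjoint. Chains are finite, and $\norm{y}$ is the size of the support of $y$. Connectivity of a set of plaquettes always refers to shared faces.

Given a set $\omega$ of \emph{open} plaquettes, a chain is open if it is supported in $\omega$. A $k$-cycle is \emph{fillable} if it is the boundary of an open chain. We write $\rank\omega$ for the dimension of the span of $\{\partial\sigma:\sigma\in\omega\}$.

Our finite complexes are powers $G^n$, where $G$ is a path with at least one edge or a cycle with at least four. These include boxes, tori and $Q_n$. Let $D\in[1,2]$ be the average degree of $G$, and let $N$ be the number of faces of $G^n$. There are $D(n-k)N/r$ plaquettes, and each face lies in between $n-k$ and $2n$ of them. A vertex is \emph{typical} if its degree is within $n^{2/3}$ of $Dn$, which is true of almost all vertices. For $\Z^n$ we put $D=2$. Every $o(1)$ refers to $n\to\infty$ and is uniform in $G$ and in the field of coefficients.

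We treat two models together.

In the \emph{independent model}, each plaquette is open with probability $p$. The parameter is $a=Dnp$, and its critical value is $a_k$.

In the \emph{gauge model}, the faces carry spins $s_\tau=\pm1$, with weight $\exp(\beta\sum_\sigma s_{\partial\sigma})$, where $s_A=\prod_{\tau\in A}s_\tau$. The parameter is $b=Dn\beta$, and its critical value is $b_k$. Take coefficients in $\Z_2$, put $p=1-e^{-2\beta}$, and give $\omega$ probability proportional to $(\frac p{1-p})^{|\omega|}2^{-\rank\omega}$. The Edwards--Sokal expansion (\cite{HS}, \cite{DS1}) gives
\begin{equation}\label{ES}
\langle s_z\rangle=\P(z\text{ is fillable}).
\end{equation}

In both models, the conditional probability that a plaquette is open lies between $p/2$ and $p$, and it increases with $p$ and with the rest of $\omega$. We use the standard consequences freely. The FKG inequality holds, and the law increases stochastically with $p$. Given any states outside a subcomplex, the law inside dominates the model on that subcomplex. The model on $\Z^n$ is the increasing limit of the models on boxes, and \eqref{ES} passes to this limit.

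Finally, let $\mathcal E$ be a nonempty increasing event depending on finitely many plaquettes. Let $H_{\mathcal E}$ be the least number of closed plaquettes which must be opened for $\mathcal E$ to occur. The inequality of \cite{GP} states that for $p<p'$,
\begin{equation}\label{GPineq}
\P_p(\mathcal E)\leq\Bigl(\frac{p(1-p')}{p'(1-p)}\Bigr)^{\E_{p'}H_{\mathcal E}}.
\end{equation}
Indeed, $|\omega|+H_{\mathcal E}$ is increasing, so FKG gives $\operatorname{Cov}(|\omega|,1_{\mathcal E})\geq\P(\mathcal E)\,\E H_{\mathcal E}$ in finite volume. The covariance is the derivative of $\P(\mathcal E)$ with respect to $\log\frac p{1-p}$, and \eqref{GPineq} follows by integration.

\section{The filling problem in a box}\label{finite}

The lattice arguments need just two facts about $G^n$. Both hold in either model.

\begin{prop}\label{sub}
Fix a parameter below the critical value, and take coefficients in a field. For every $\delta>0$ there is $\epsilon>0$ such that, with probability $1-o(1)$, every open chain $y$ in $G^n$ with $\norm{y}\geq\delta N$ has $\norm{\partial y}>\epsilon N$.
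\end{prop}

\begin{prop}\label{super}
Fix a parameter above the critical value, and use integer coefficients in the independent model. There is $t<1/(2r^2)$ with the following property. Fix $M\geq1$, let $G=[0,M]$, and let $x$ be a uniformly random vertex of $[0,M]^{n-k-2}$. Consider the set of plaquettes $\sigma$ of $[0,M]^{k+2}$ for which $\partial(\sigma\times x)$ is not fillable in $G^n$. This set converges in law to the set of plaquettes having a marked face, where the faces of $[0,M]^{k+2}$ are marked independently with probability $t$.
\end{prop}

By permuting coordinates, we see that an event of probability $\alpha$ for a uniformly random plaquette or face of $G^n$ has probability at most $(M+1)^{k+2}\alpha$ for a given plaquette or face of $[0,M]^{k+2}\times x$. We use this without further comment.

\subsection{Pinning}

For a function $\psi$ on sets of faces, write $\psi(\tau\mid A)=\psi(A\cup\{\tau\})-\psi(A)$.

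\begin{lem}\label{pin}
There is a random set $P$ of faces, with $\E|P|=o(N)$, such that for a uniformly random incident pair $\tau\subset\sigma$,
$$\E\bigl[\psi(\tau\mid P)-\psi(\tau\mid P\cup\sigma_\tau)\bigr]=o(1),$$
uniformly over all submodular $\psi$ whose increments lie in $[0,1]$.
\end{lem}

\begin{proof}
Let $P_j$ be the union of $j$ independent sets, each containing the faces independently with probability $n^{-1/r}$. Put $J=\lfloor n^{1/(2r)}\rfloor$, and let $P=P_j$ with $j$ uniform in $\{0,\dots,J-1\}$.

Fix $\tau$ and $\eta>0$. Let $\mathcal W_j$ be the event that at least $\eta(n-k)$ plaquettes $\sigma\supset\tau$ satisfy $\psi(\tau\mid P_j)-\psi(\tau\mid P_j\cup\sigma_\tau)\geq\eta$. The sets $\sigma_\tau$ are disjoint, and each lies in the next random set with probability $n^{-1+1/r}$. So, given $\mathcal W_j$, at least one of these plaquettes has $\sigma_\tau\subset P_{j+1}$ with probability at least $1/2$. By submodularity,
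$$\E\bigl[\psi(\tau\mid P_j)-\psi(\tau\mid P_{j+1})\bigr]\geq\tfrac\eta2\,\P(\mathcal W_j).$$
The left sides sum to at most $1$. Hence the expectation in the lemma is at most $2\eta+2/(\eta J)$.
\end{proof}

\subsection{The independent model}

Consider the incidence graph between faces and open plaquettes. Explore it to a bounded depth, starting from boundedly many distinct faces near a typical vertex. Each face that we meet lies in $(1+o(1))Dn$ plaquettes, and only boundedly many of these contain another face already met. So the explored neighbourhoods are disjoint with probability $1-o(1)$. They converge to independent copies of the tree $T_a$ in which a face has a Poisson$(a)$ number of children and a plaquette has $r-1$.

For $a>a_k$, let $t=t(a)$ be the smallest root of $t=e^{-a(1-t)^{r-1}}$, and put
$$u(a)=t-1+at(1-t)^{r-1}+\frac ar(1-t)^r.$$
For $a\leq a_k$ put $u(a)=0$. By Lemma \ref{tech1}, $t(a)$ is smooth and less than $1/(2r^2)$. Differentiating gives $u'(a)=(1-t)^r/r$ for $a>a_k$.

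We need a result of Bordenave, Lelarge and Salez \cite{BLS}, which combines their theorem on continuity of the matching number with their computation for cuckoo hashing. \emph{If bipartite graphs with $N$ vertices on one side, and all degrees equal to $r$ on the other, converge locally to $T_a$, then their maximum matchings have size $(a/r-u(a)+o(1))N$.} Applied to disjoint unions of independent samples, this gives the same formula for $\E\nu$, where $\nu$ is the matching number of our incidence graph.

\begin{lem}\label{rank}
Over every field, $\E\rank\omega=(a/r-u(a)+o(1))N$.
\end{lem}

\begin{proof}
A nonzero minor contains a matching, so $\rank\omega\leq\nu$. We prove the opposite inequality up to $o(N)$.

Take $P$ from Lemma \ref{pin}, independently of $\omega$. Call a face \emph{frozen} if it lies in the span of $P$ and the boundaries of the open plaquettes. Fix a small $\eta>0$. By Russo's formula, there is $a'\in[a-\eta,a]$ at which the expected number of open plaquettes pivotal for freezing a random face is at most $a/\eta$. Work at $a'$, and put $K=a/\eta^2$. In expectation, at most $\eta N$ frozen faces have more than $K$ pivotal plaquettes.

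Call an open plaquette \emph{redundant} if its boundary is in the span of $P$ and the other open boundaries. Apply Lemma \ref{pin} with $\psi(A)$ equal to the dimension of the span of $A$ modulo open boundaries. It shows that only an $o(1)$ proportion of all plaquettes have both an unfrozen face and a boundary in the span of $P$ and the open boundaries. Opening such a plaquette changes no span. Hence the set $Z$ of redundant plaquettes with an unfrozen face has expected size $p\cdot o(nN)=o(N)$.

Let $U$ be the set of unfrozen faces which belong to no plaquette of $Z$. Let $\omega_U$ be the set of open plaquettes with a face in $U$. None of these is redundant, so
\begin{equation}\label{split}
\rank\omega=|\omega_U|+\rank(\omega\setminus\omega_U).
\end{equation}

Take a frozen face with at most $K$ pivotal plaquettes, and express it in terms of $P$ and open boundaries. Let $S$ be the set of plaquettes of $\omega_U$ which occur in this expression. They are not redundant, so they are pivotal, and $|S|\leq K$. Consider the incidence graph between $S$ and its faces in $U$. Each face has degree at least $2$, because it has to cancel. An open plaquette cannot have exactly one unfrozen face, so each plaquette also has degree at least $2$, unless it shares a face with a member of $Z$. Therefore $S$ lies in the set $Z'$ of open plaquettes within distance $2K+2$ of $Z$, or of a cycle of length at most $2K$, in the full incidence graph. That graph converges locally to a locally finite tree, so $\E|Z'|=o(N)$.

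Thus, in expectation, all but $(\eta+o(1))N$ of the faces outside $U$ lie in the span of $P$ and the boundaries of $Z'\cup(\omega\setminus\omega_U)$. By \eqref{split},
$$\E\rank\omega\geq\E\bigl(|\omega_U|+N-|U|\bigr)-(\eta+o(1))N.$$
The plaquettes of $\omega_U$ and the faces outside $U$ cover every edge of the incidence graph, so their number is at least $\nu$. Raising $a'$ to $a$ adds at most $\eta N$ to $\E\nu$ and does not lower the rank. Since $\eta$ is arbitrary, we are done.
\end{proof}

\begin{cor}\label{shadow}
Over $\Z$ or any field, the probability that the boundary of a random plaquette is fillable tends to $0$ if $a<a_k$, and to $(1-t(a))^r$ if $a>a_k$.
\end{cor}

\begin{proof}
Over a field, $\frac d{dp}\E\rank\omega$ is the expected number of plaquettes whose boundary cannot be filled by other open plaquettes. This decreases with $p$. So $\E\rank\omega$ is concave, and we may differentiate the limit in Lemma \ref{rank}. That settles the case of fields, and the case of $\Q$ gives the upper bound for $\Z$.

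For the lower bound over $\Z$, fix $a_1\in(a_k,a)$. Write $\omega=\omega_1\cup\omega_2$, where $\omega_1$ has parameter $a_1$ and $\omega_2$ is independent, with density $p_2$ of order $1/n$. Let $T$ be the torsion subgroup of the group of $k$-chains modulo the boundaries of $\omega_1$, and let $g=\sum_\ell\dim(T/\ell T)$, summed over the primes. Each term is the difference between the ranks of $\omega_1$ over $\Q$ and over $\Z_\ell$, so it has expectation $o(N)$. As in \cite{HKP}, Hadamard's inequality gives $|T|\leq r^{N/2}$, so the primes above $L$ contribute at most $N\log r/\log L$. Hence $\E g=o(N)$.

Any family in $T$ has a subfamily of size at most $g$ which generates the same subgroup $A$: for each $\ell$, choose members forming a basis of $A/\ell A$. So at most $g$ members of a family lie outside the subgroup generated by the others. Let $S$ be the set of plaquettes whose boundary is rationally fillable in $\omega_1$. Their boundaries define elements of $T$, and we apply the last remark to $S\cap\omega_2$. Taking expectations over $\omega_2$,
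$$p_2\sum_{\sigma\in S}\P(\partial\sigma\text{ is not integrally fillable in }\omega\mid\omega_1)\leq g.$$
So only $o(nN)$ plaquettes of $S$ fail, in expectation. Now let $a_1\to a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sub} for the independent model]
Fix $a'\in(a,a_k)$. Obtain $\omega$ from a sample $\omega'$ at $a'$ by keeping each plaquette with probability $a/a'$. By Lemma \ref{rank}, with probability $1-o(1)$ we have $|\omega'|\leq a'N$, and the cycles in $\omega'$ form a space of dimension at most $\epsilon N$. Fix such an $\omega'$.

For a set $A$ of at most $\epsilon N$ faces, the chains in $\omega'$ with boundary supported in $A$ form a space of dimension at most $2\epsilon N$. Those which survive in $\omega$ form a subspace, which is cut out by the vanishing of at most $2\epsilon N$ coordinates. A given subspace whose support has size at least $\delta N$ survives with probability at most $(a/a')^{\delta N}$. So the probability of failure is at most
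$$\binom N{\leq\epsilon N}\binom{a'N}{\leq2\epsilon N}(a/a')^{\delta N},$$
which tends to $0$ if $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{super} for the independent model]
In a rooted tree, call a face \emph{$j$-loose} if each of its children has a $(j-1)$-loose child, no face being $0$-loose. The root of $T_a$ is $j$-loose with probability $t_j$, where $t_0=0$ and $t_{j+1}=e^{-a(1-t_j)^{r-1}}$. This sequence increases to $t=t(a)$.

Mark a face $\tau$ of $G^n$ if its neighbourhood of radius $2j$ in the incidence graph is a tree with a $j$-loose root. On $[0,M]^{k+2}\times x$, the marks are asymptotically independent with probability $t_j$. If $\tau$ is marked, we can choose loose descendants recursively and give them suitable signs. This produces an integer cochain, supported in that neighbourhood, which equals $1$ on $\tau$ and vanishes on all open boundaries. So, outside an event of probability $o(1)$, a plaquette with a marked face has an unfillable boundary.

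A random plaquette has no marked face with probability $(1-t_j)^r+o(1)$. By Corollary \ref{shadow}, the probability that it has no marked face and yet has an unfillable boundary tends to $(1-t_j)^r-(1-t)^r$. Let $j\to\infty$.
\end{proof}

\subsection{The gauge model}

It will be useful to add an external field $h\geq0$. Put
$$F(b,h)=\frac1N\log\Bigl(2^{-N}\sum_s\exp\Bigl(\beta\sum_\sigma s_{\partial\sigma}+h\sum_\tau s_\tau\Bigr)\Bigr).$$

\begin{lem}\label{free}
$F(b,h)=\max_{0\leq m\leq1}\bigl[\frac br m^r+hm-I(m)\bigr]+o(1)$.
\end{lem}

\begin{proof}
By the Gibbs variational principle, $NF$ is the maximum, over all laws of the spins, of the expected exponent minus the relative entropy with respect to the uniform law. Independent spins with mean $m$ give the lower bound.

For the upper bound, take the Gibbs law. Apply Lemma \ref{pin} with $\psi(A)$ equal to the entropy, in bits, of the spins in $A$. Let $\mu_\tau$ be the conditional mean of $s_\tau$ given the spins in $P$. The lemma says that, conditionally, each spin of a random plaquette has mutual information $o(1)$ with the others. By Pinsker's inequality, the conditional mean of $s_{\partial\sigma}$ differs from $\prod_{\tau\subset\sigma}\mu_\tau$ by $o(1)$ on average. This product is at most $\frac1r\sum_{\tau\subset\sigma}|\mu_\tau|^r$, and almost every face lies in $(1+o(1))Dn$ plaquettes. So the expected exponent is at most
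$$\sum_\tau\E\Bigl[\frac br|\mu_\tau|^r+h|\mu_\tau|\Bigr]+o(N).$$
By subadditivity of entropy, the relative entropy is at least $\sum_\tau\E I(|\mu_\tau|)-\E|P|\log2$. Subtracting proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sub} for the gauge model]
Fix $b'\in(b,b_k)$, with inverse temperature $\beta'$, and put $w=\tanh\beta$ and $w'=\tanh\beta'$. By Lemma \ref{free} and the definition of $b_k$, we have $F(b',0)=o(1)$. So for every $k$-chain $z$,
$$\sum_{\partial y=z}(w')^{\norm{y}}=2^{-N}\sum_ss_z\prod_\sigma(1+w's_{\partial\sigma})\leq e^{NF(b',0)}=e^{o(N)}.$$

Let $Z(\omega)$ be the space of open cycles. The law of $\omega$ is the independent law of density $w$, reweighted by $|Z(\omega)|$, and the normalizing constant is at least $1$. Suppose that $\omega$ contains a chain $y$ with $\norm{y}\geq\delta N$ and $\norm{\partial y}\leq\epsilon N$. The members of $y+Z(\omega)$ have average size at least $\delta N/2$ and maximum size at most $nN$. So a proportion at least $\delta/4n$ of them have size at least $\delta N/4$. The probability of failure is therefore at most
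$$\frac{4n}\delta\sum_{\substack{\norm{y}\geq\delta N/4\\ \norm{\partial y}\leq\epsilon N}}w^{\norm{y}}\leq\frac{4n}\delta\binom N{\leq\epsilon N}(w/w')^{\delta N/4}e^{o(N)}.$$
Since $w/w'\to b/b'<1$, this tends to $0$ if $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{super} for the gauge model]
By Lemma \ref{tech2}, the maximum in Lemma \ref{free} at $h=0$ is attained at a single point $m$. It is the largest root of $m=\tanh(bm^{r-1})$, and $t=1-m$ is less than $1/(2r^2)$.

Since $F$ is convex in $b$, the average of $\langle s_{\partial\sigma}\rangle$ over all plaquettes tends to $m^r$. Since $F$ is convex in $h$, the average of $\langle s_\tau\rangle_h$ is at least $m-o(1)$ for each fixed $h>0$. Choose $h=h_n\to0$ so slowly that this remains true.

We claim that every bounded set $A$ of faces at bounded distance from a typical vertex satisfies
\begin{equation}\label{moment}
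\langle s_A\rangle_h\leq m^{|A|}+o(1).
\end{equation}
Put $m_0=1$ and $m_{j+1}=\tanh(bm_j^{r-1})$, so that $m_j$ decreases to $m$. It suffices to prove \eqref{moment} with $m_j$ in place of $m$, for all such $A$, by induction on $j$. Let $v_\tau=\beta\sum_{\sigma\supset\tau}s_{\sigma_\tau}$. The sets $\sigma_\tau$ are disjoint, so the inductive hypothesis gives $\langle v_\tau^{2l}\rangle_h\leq(bm_j^{r-1})^{2l}+o(1)$ for every fixed $l$. Hence $|v_\tau|\leq bm_j^{r-1}+o(1)$ with probability $1-o(1)$. Only boundedly many plaquettes have two faces in $A$, and $\beta,h\to0$. So the conditional mean of $s_A$, given the spins outside $A$, is $\prod_{\tau\in A}\tanh v_\tau+o(1)$. This completes the induction.

In the Edwards--Sokal expansion, the field adds for each face $\tau$ a ghost plaquette with boundary $\tau$. The resulting random set $\omega_h$ satisfies FKG and \eqref{ES}, now for all $k$-chains $z$, and it can be coupled so as to contain $\omega$. Mark a face if it is not fillable in $\omega_h$. The probability that no face of $A$ is marked is at most $\langle s_A\rangle_h$, and by FKG it is at least $\prod_{\tau\in A}\langle s_\tau\rangle_h$. By \eqref{moment} and the choice of $h$, almost all faces have $\langle s_\tau\rangle_h=m+o(1)$. So the marks on $[0,M]^{k+2}\times x$ are asymptotically independent with probability $t$.

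For a random plaquette $\sigma$, consider the event that $\sigma$ has no marked face, and the event that $\partial\sigma$ is fillable in $\omega$. Each has probability $m^r+o(1)$. Each implies that $\partial\sigma$ is fillable in $\omega_h$, which by \eqref{moment} has probability at most $m^r+o(1)$. So the two events agree with probability $1-o(1)$.
\end{proof}

\section{The filling problem in the lattice}\label{lattice}

\subsection{The area law}

We show that below the critical value, large chains with small boundary are exponentially unlikely.

\begin{thm}\label{tail}
Consider either model on $\Z^n$ or $Q_n$, with a fixed parameter below the critical value and coefficients in a field. There are $\epsilon,\kappa>0$ and $n_0$, independent of the field, such that the following holds for all $n\geq n_0$, all $s\geq1$ and every face $\tau_0$. With probability at least $1-2e^{-\kappa s}$, there is no open chain $y$ with $\norm{y}=s$ and $\norm{\partial y}\leq\epsilon s$ whose support is connected and has $\tau_0$ as a face.
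\end{thm}

\begin{proof}
By monotonicity we may assume that the parameter is at least $1$. Fix a larger parameter which is still below the critical value, and let $p'$ correspond to it. There is $C_0=C_0(k)\geq1$ such that $np'\leq C_0$, and such that $p'$ times the number of plaquettes of a cube or torus lies between $N/C_0$ and $C_0N$. Put $\theta=1/(32(2r+1)^2)$. The constants $\delta$ and $\epsilon$ will be chosen along the way.

Let $S$ be the support of such a chain. Call a face \emph{free} if it lies in exactly one plaquette of $S$. Free faces appear in $\partial y$, so there are at most $\epsilon s$ of them.

We first find many plaquettes which can be removed from $S$ harmlessly. For each face, join the plaquettes of $S$ which contain it by a path. This gives a connected graph on $S$ with degrees at most $2r$, in which at least $(1-\epsilon)s$ vertices have degree at least $3$. A maximal family of vertex-disjoint three-edge stars has at least $(1-\epsilon)s/(4(2r+1))$ members. A spanning tree containing these stars has at least as many leaves. Discard the leaves which have a free face, and take a largest independent subset $R$ of the rest. If $\epsilon\leq1/(10(2r+1))$, then $|R|\geq4\theta s$. Removing any subset of $R$ leaves $S$ connected and does not change its set of faces.

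Call a ridge \emph{heavy} if it lies in at least $\delta n$ faces of $S$. Call a plaquette of $S$ \emph{dense} if all of its ridges are heavy. There are at most $r^2s$ incidences between ridges and faces of $S$.

\begin{case}[fewer than $2\theta s$ plaquettes are dense]
Here a direct count is enough. Remove from $S$ a set of $j=\lceil\theta s\rceil$ plaquettes of $R$ which are not dense. What remains is connected and has $\tau_0$ as a face, so there are at most $(2ern)^{s-j}$ possibilities for it. It determines the faces of $S$, and hence the heavy ridges. Each removed plaquette is determined by a ridge which is not heavy, together with two faces of $S$ containing that ridge. So it is one of at most $r^2\delta ns$ candidates.

A given set $S$ is open with probability at most $p^s$. The probability of this case is therefore at most
$$(2ern)^{s-j}\binom{r^2\delta ns}jp^s\leq(2erC_0)^s\Bigl(\frac{er^2C_0\delta}\theta\Bigr)^{\theta s}\leq2^{-s},$$
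once $\delta$ is small enough in terms of $k$.
\end{case}

\begin{case}[at least $2\theta s$ plaquettes are dense]
We will place a fixed proportion of $S$ in one of $e^{o(s)}$ small sets, and then show that each of these sets is unlikely to be used.

There are at most $h=r^2s/(\delta n)$ heavy ridges. The \emph{neighbours} of a ridge are its unit translates in the directions transverse to it. Let $H$ be the set of heavy ridges with at least $n^{1/4}$ heavy neighbours. A dense plaquette containing a given ridge is determined by two heavy neighbours of that ridge. So at most $h\sqrt n\leq\theta s$ dense plaquettes have a ridge outside $H$. Let $X$ be the set of all plaquettes which contain a ridge of $H$. Then
\begin{equation}\label{container}
|S\cap X|\geq\theta s,\qquad p'|X|\leq2n^2hp'\leq Ks,\qquad\text{where }K=2r^2C_0/\delta.
\end{equation}

To count the possibilities for $H$, choose a maximal $H_0\subset H$ whose members have disjoint sets of heavy neighbours. Then $|H_0|\leq j=\lfloor hn^{-1/4}\rfloor$. List the barycentres of $H_0$ in the order in which a depth-first traversal of $S$ meets them, repeating the last one until there are $j$ entries. The polygon from the barycentre of $\tau_0$ through these points has $\ell^1$-length at most $5s$. Its doubled increments form a vector in $\Z^{nj}$ of $\ell^1$-norm at most $10s$. Every ridge of $H$ shares a neighbour with a ridge of $H_0$. So the number of possibilities for $H$, and hence for $X$, is at most
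\begin{equation}\label{entropy}
2^{nj}\binom{10s+nj}{nj}(4en^2)^h\leq\exp\bigl(O(sn^{-1/4}\log n)\bigr).
\end{equation}

Now fix $X$. Let $\mathcal E$ be the event that some open chain, within distance $s+1$ of $\tau_0$, has at most $s$ plaquettes, at least $\theta s$ of them in $X$, and boundary of size at most $\epsilon s$. We claim that
\begin{equation}\label{far}
\P_{p'}(H_{\mathcal E}\geq\epsilon s)\geq\tfrac12.
\end{equation}

Suppose not, and take $\epsilon\leq\theta/2$. When $H_{\mathcal E}<\epsilon s$, we can delete the closed plaquettes from a witnessing chain. So, with probability greater than $1/2$, there is an open chain with at most $s$ plaquettes, at least $\theta s/2$ of them in $X$, and boundary of size at most $(r+1)\epsilon s$. This is a local increasing event. If we are in $\Z^n$, it therefore also has probability greater than $1/2$ on a sufficiently large torus. In either case we are now in a complex $G^n$ whose automorphisms act transitively on plaquettes. Counting open plaquettes gives $s\leq4C_0N/\theta$.

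Put $\lambda=\theta/(4K^2C_0)$ and $l=\lceil\lambda N/s\rceil$. Let $X_1,\dots,X_l$ be the images of $X$ under independent uniformly random automorphisms. Let $y_i$ be a chain as above for $X_i$ if there is one, and $0$ otherwise. Let $A_i$ be the part of its support in $X_i$. Then $\E\sum|A_i|\geq\theta ls/4$. The members of $A_i\cap A_{i'}$ are open plaquettes of $X_i\cap X_{i'}$, so \eqref{container} gives
$$\E\sum_{i<i'}|A_i\cap A_{i'}|\leq\binom l2\frac{C_0K^2s^2}N\leq\frac{\theta ls}8.$$
Thus $\bigcup A_i$ has expected size at least $\theta ls/8$, while its size never exceeds $ls$. With probability at least $\theta/16$, its size is at least $\theta ls/16$.

The sum of a uniformly random subfamily of the $y_i$ contains any given plaquette of this union with probability at least $1/2$. So, with probability at least $\theta/16$, there is an open chain $y'$ with
$$\norm{y'}\geq\frac{\theta\lambda}{32}N,\qquad\norm{\partial y'}\leq(r+1)\epsilon\Bigl(\lambda+\frac{4C_0}\theta\Bigr)N.$$
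For small $\epsilon$ and large $n$, this contradicts Proposition \ref{sub}. That proves \eqref{far}.

By \eqref{far} and \eqref{GPineq}, we have $\P_p(\mathcal E)\leq e^{-\gamma\epsilon s}$, where $\gamma>0$ depends only on the two parameters. By \eqref{entropy}, the probability of this case is at most $e^{-\gamma\epsilon s/2}$ for large $n$.
\end{case}

It remains to check the order of the constants. The numbers $\theta$, $\delta$, $K$ and $\lambda$ depend only on $k$. Proposition \ref{sub} then determines $\epsilon$, and we take $\kappa=\min\{\log2,\gamma\epsilon/2\}$. The number $n_0$ is chosen last. It does not depend on $s$, because Proposition \ref{sub} is uniform in the size of the torus.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{A} and \ref{B}]
An integral filling is also a rational one, so we may work over a field. Suppose that $\partial y=\partial B$. The connected components of $y$ have boundaries with disjoint supports, and every cycle supported in $\partial B$ is a multiple of $\partial B$. So a single component fills $\partial B$. Projecting it to the plane of $B$ shows that it has at least $\norm{B}$ plaquettes.

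If all sides of $B$ are at least $r/\epsilon$, then $\norm{\partial B}\leq\epsilon\norm{B}$. Applying Theorem \ref{tail} at a face of $\partial B$ gives
$$\P(\partial B\text{ is fillable})\leq\sum_{s\geq\norm{B}}2e^{-\kappa s}\leq e^{-\kappa\norm{B}/2}$$
for large boxes. Monotonicity covers all smaller parameters, and \eqref{ES} gives the statement about Wilson loops.
\end{proof}

\subsection{The perimeter law}

The idea is to use almost all of the dimensions to fill the boundaries of single plaquettes, and the remaining $k+2$ to steer around the failures.

\begin{proof}[Proof of the lower bounds in Theorems \ref{A} and \ref{B}]
In the independent model it is enough to treat $\Z$. By monotonicity, we may assume that the parameter exceeds its critical value by exactly $\eta$. Let $t$ be given by Proposition \ref{super} for an excess of $\eta/2$. Put $d=k+2$ and $\alpha=(4d)^{-11^d}$. Since $2r^2t<1$, we can choose $R$ so that
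$$(2R+1)^d(2r^2t)^R<\alpha.$$
We also take $R$ so large that the same $p$, on the box $[0,5R]^n$, gives a parameter with excess at least $\eta/2$. This is possible because the average degree of a long path is close to $2$.

Given a vertex $x$ of $[0,5R]^{n-d}$, let $\mathcal A$ be the following decreasing event. There is a path of unit cubes in $[0,5R]^d$, starting in $[2R,3R]^d$ and ending outside $[R,4R]^d$, which crosses only plaquettes $\sigma$ for which $\partial(\sigma\times x)$ is not fillable within $[0,5R]^n$.

In the limiting model of Proposition \ref{super}, such a path gives $R+1$ distinct marked faces, the first in $[2R,3R]^d$, with consecutive ones lying in a common unit cube. The unit cubes containing a given face form a copy of $[0,1]^k\times[0,2]^2$, which has $9+24k+8k(k-1)=2r^2+1$ faces. So the limiting probability is less than $\alpha$. For large $n$ we can therefore fix $x$ so that $\P(\mathcal A)\leq\alpha$ in the model on $[0,5R]^n$.

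Now pass to $\Z^n$. Call a plaquette $\sigma$ of $\Z^d$ \emph{blocked} if $\partial(\sigma\times x)$ is not fillable. Join two adjacent unit cubes of $\Z^d$ when the plaquette between them is blocked, and call the resulting components \emph{clusters}.

Tile $\Z^d$ by blocks of side $R$. Suppose that the cluster of a given cube reaches $\ell^\infty$-distance $h\geq3R$ from it. Then the cluster meets a self-avoiding path of $j=\lfloor h/R\rfloor$ blocks, and the corresponding translate of $\mathcal A$ occurs at each of them. At least $j/11^d$ of these translates depend on disjoint boxes, and each has conditional probability at most $\alpha$ given the others. Hence
\begin{equation}\label{decay}
\P(\text{the cluster reaches distance }h)\leq(2d)^j\alpha^{j/11^d}=2^{-\lfloor h/R\rfloor}.
\end{equation}
In particular, all clusters are finite almost surely.

By symmetry we may place $B$ in $\Z^{k+1}\times\{0\}\subset\Z^d$, identifying $\Z^d$ with $\Z^d\times x$. The wall of the cylinder $B\times[0,\infty)$ consists of the plaquettes $\tau\times[h,h+1]$, for $\tau$ in $\partial B$ and $h\geq0$. For $h<3R$, require this plaquette to be open. For $h\geq3R$, require that the cluster of the adjacent cube inside the cylinder does not reach distance $h$. All of these events are increasing. By FKG and \eqref{decay}, they hold together with probability at least
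$$\Bigl((p/2)^{3R}\prod_{h\geq3R}\bigl(1-2^{-\lfloor h/R\rfloor}\bigr)\Bigr)^{\norm{\partial B}}\geq n^{-C\norm{\partial B}}.$$

Suppose that they hold. Take the clusters of the cubes lying directly above the blocked plaquettes of $B$, and let $V$ be the sum of their cubes inside the cylinder. Orient $V$ so that its bottom cancels against $B$, and put $y=B+\partial V$. Then $\partial y=\partial B$.

No plaquette of $y$ is blocked. The blocked plaquettes of $B$ have been cancelled. A plaquette of $y$ in the interior of the cylinder separates two different clusters. A plaquette of $y$ in the wall is adjacent to a cube whose cluster reaches the base, so it has height less than $3R$ and is open. Replacing each plaquette of $y$ by an open filling of its boundary gives an open filling of $\partial B$.
\end{proof}

\section{Two numerical lemmas}\label{tech}

The perimeter law used the fact that the density $t$ of marked faces is already small just above the critical value. We check this for each model.

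\begin{lem}\label{tech1}
For $a>a_k$, the root $t(a)$ is less than $1/(2r^2)$ and depends smoothly on $a$.
\end{lem}

\begin{proof}
The function $f(t)=r(1-t)+(1+(r-1)t)\log t$ tends to $-\infty$ at $0$. For $r=4$ we have $f(\frac1{32})=\frac{31}8-\frac{35}{32}\log32>0.08$. For $r\geq6$,
$$f\Bigl(\frac1{2r^2}\Bigr)\geq r-\frac1{2r}-\Bigl(1+\frac1{2r}\Bigr)\log(2r^2)>0.$$
So $t^*<1/(2r^2)$. For $0<t\leq1/(2r^2)$ we have $(r-1)t\log(1/t)<1/2<1-t$. This says that $-\log t/(1-t)^{r-1}$ has negative derivative there. That function maps $(0,t^*)$ onto $(a_k,\infty)$, and $t(a)$ is its inverse.
\end{proof}

\begin{lem}\label{tech2}
For $b>b_k$, the function $g(m)=\frac brm^r-I(m)$ has a unique maximizer on $[0,1]$. It is the largest root of $m=\tanh(bm^{r-1})$, and it exceeds $1-1/(2r^2)$.
\end{lem}

\begin{proof}
We have $g'(m)=m^{r-1}\bigl(b-\artanh(m)/m^{r-1}\bigr)$. The quotient is a positive combination of even integer powers of $m$. It is strictly convex on $(0,1)$ and tends to infinity at both ends. Since $\max g>0=g(0)$, the derivative has exactly two zeros in $(0,1)$, and the larger one is the maximizer.

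At this point, $g(m)>0$ reads $m\artanh(m)/I(m)>r$. Now
$$m\artanh m=\sum_{j\geq1}\frac{m^{2j}}{2j-1},\qquad I(m)=\sum_{j\geq1}\frac{m^{2j}}{2j(2j-1)}.$$
The ratios of the coefficients increase, so the ratio of the two functions increases with $m$. At $m=1-1/(2r^2)$, the numerator is less than $\log(2r)$ and the denominator is at least $I(31/32)>0.6$. Since $\log(2r)<0.6r$ for $r\geq4$, the maximizer lies to the right of this point.
\end{proof}

\section{Cycles in the random cube}

We finish with the higher-dimensional counterpart of the phase transition of \cite{AKS}. Unlike the giant component of a graph, the set of fillable plaquette boundaries appears with a jump in density.

\begin{thm}\label{cube}
Keep the $(k+1)$-cells of $Q_n$ independently with probability $a/n$, and take coefficients in any field.
\begin{enumerate}
\item If $a<a_k$, there is $C$ such that, with probability $1-o(1)$, every open $(k+1)$-cycle is a sum of open cycles with at most $Cn$ plaquettes each. The expected proportion of plaquettes with fillable boundary tends to $0$.
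\item If $a>a_k$, the space of open $(k+1)$-cycles has expected dimension $(u(a)+o(1))2^{n-k}\binom nk$, where $u(a)>0$. The expected proportion of plaquettes with fillable boundary tends to $(1-t(a))^r$, which exceeds $1-1/(2r)$.
\end{enumerate}
\end{thm}

\begin{proof}
The connected components of a cycle are cycles. The cube has at most $3^n$ faces, so Theorem \ref{tail} and a union bound exclude components with more than $Cn$ plaquettes once $\kappa C>\log3$. The space of open cycles has dimension $|\omega|-\rank\omega$, whose expectation is given by Lemma \ref{rank}. It is positive in the limit because $u(a_k)=0$ and $u'>0$ beyond $a_k$. The proportions are given by Corollary \ref{shadow} and Lemma \ref{tech1}.
\end{proof}

\end{document}
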